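# Matching in Distributed Graphs: Tight Ratios for Simultaneous Protocols

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose that the edges of a massive graph are divided adversarially among $k$ machines. Each machine sends one message of near-linear size to a coordinator, who must output a large matching. This is the *simultaneous model*, and it captures composable coresets as well as linear sketches.

The best approximation ratio in this model has been understood only up to constant factors. To our knowledge, it was not even known whether two machines can beat the ratio $1/2$ obtained by sending maximum matchings.

In this paper, we determine the optimal ratio for every fixed $k\ge2$ in both standard versions of the model. If the edges of a general graph are partitioned arbitrarily, it is exactly $8/(4k+5)$. In particular, two machines achieve $8/13$, strictly less than the $2/3$ possible with one-way communication. If the vertices on one side of a bipartite graph are partitioned, it is exactly $(1+2\sqrt{k-1})/(k+2\sqrt{k-1})$. Both ratios are attained by deterministic coresets of linear size. Improving either by any constant requires $n^{1+\Omega(1/\log\log n)}$ bits, even for randomized protocols with arbitrary messages.

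## 1 Introduction

Maximum matching is a basic problem in the study of massive graphs, and a central question is how well it can be approximated from a summary of near-linear size. The exact answer is known in some models. It is $2/3$ for two-party one-way communication in bipartite graphs [GKK12], and it was recently shown to be $1/2$ for single-pass streaming [AJX26]. We answer this question for machines that summarize their data independently of one another.

**Composable Coresets:** A natural way to process a distributed graph is to let each machine select a sparse subgraph of its input, and then solve the problem on the union. Such subgraphs are called *composable coresets*. If the edges are partitioned at random, coresets achieve a constant ratio for any number of machines [AK17, ABB+19, KMT21]. If the partition is adversarial, the ratio must deteriorate as the number of machines grows [Kon15, AKLY16]. Our subject is the precise rate of this deterioration.

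### Background

We write $\mu(G)$ for the size of a maximum matching of $G$.

**Definition 1.1.** In the *simultaneous model*, player $i\in[k]$ holds a subgraph $G_i$ of an $n$-vertex graph $G=G_1\cup\dots\cup G_k$. Using public randomness, each player sends one message to a coordinator who has no input. A protocol has *ratio* $\alpha$ if on every input, with probability at least $2/3$, the coordinator outputs a matching of $G$ of size at least $\alpha\mu(G)$. There are two versions:

1. In an *edge partition*, the graphs $G_i$ are edge-disjoint and otherwise arbitrary.
2. In a *vertex partition*, $G(L,R)$ is bipartite, $L$ is partitioned into $L_1,\dots,L_k$, and $G_i$ consists of all edges incident to $L_i$.

For edge partitions, sending a maximum matching of each $G_i$ gives ratio $1/k$. We know of no better guarantee in the literature for fixed $k$. On the negative side, the one-way lower bound of Goel, Kapralov, and Khanna [GKK12] rules out beating $2/3$ with near-linear messages. Konrad [Kon15] and Assadi, Khanna, Li, and Yaroslavtsev [AKLY16] proved strong lower bounds for polynomially many players.

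Vertex partitions were studied by Dobzinski, Nisan, and Oren [DNO14] with one left vertex per player. For general $k$, the following locates the threshold up to a constant factor.

**Proposition 1.2** ([AKLY16]). *For vertex partitions, ratio $\Omega(1/\sqrt k)$ is achievable with near-linear communication, while ratio $\omega(1/\sqrt k)$ requires superlinear communication.*

It is instructive to try the standard matching sparsifier, the $(\beta,\beta^-)$-EDCS of Bernstein and Stein [BS15]. In this subgraph, the degrees of the endpoints sum to at most $\beta$ on every present edge, and to at least $\beta^-$ on every missing edge.

Take sets $X,Y,A_1,B_1,\dots,A_k,B_k$ of size $m$. Player $i$ holds a $d$-regular bipartite graph between $X$ and $A_i$, another between $Y$ and $B_i$, and a perfect matching between $A_i$ and $B_i$. Player 1 also holds a pendant edge at each vertex of $X\cup Y$. Dropping the $A_i$–$B_i$ matching leaves a $(2d+1,2d)$-EDCS of $G_i$. The union of these subgraphs is covered by $X\cup Y$, whereas $\mu(G)=(k+2)m$. For two players, the EDCS therefore does no better than the trivial ratio $1/2$.

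### Our Contribution

**Our Results:** We determine both thresholds exactly.

**Theorem 1** (Edge partitions). *Let $k\ge2$.*

1. *A deterministic polynomial-time algorithm maps every graph $G$, not necessarily bipartite, to a subgraph $H(G)$ with at most $40\mu(G)$ edges, such that for all $G_1,\dots,G_k$,*
$$\mu\big(H(G_1)\cup\dots\cup H(G_k)\big)\ \ge\ \frac{8}{4k+5}\cdot\mu(G_1\cup\dots\cup G_k).$$
2. *For fixed $k$ and $\varepsilon>0$, every protocol with ratio $\frac8{4k+5}+\varepsilon$ needs messages of $n^{1+\Omega(1/\log\log n)}$ bits, even on bipartite graphs.*

**Theorem 2** (Vertex partitions). *Let $k\ge2$ and $\theta=\sqrt{k-1}$.*

1. *A deterministic protocol in which player $i$ sends at most $(4\theta+3)\mu(G_i)$ edges has ratio $\frac{1+2\theta}{(1+\theta)^2}$.*
2. *For fixed $k$ and $\varepsilon>0$, every protocol with ratio $\frac{1+2\theta}{(1+\theta)^2}+\varepsilon$ needs messages of $n^{1+\Omega(1/\log\log n)}$ bits.*

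The algorithm of Theorem 1 does not need to know $k$. Table 1 lists some values.

| $k$ | 2 | 3 | 4 | 5 | 10 | large $k$ |
|---|---|---|---|---|---|---|
| Sending maximum matchings | .500 | .333 | .250 | .200 | .100 | $1/k$ |
| Optimal, edge partition | .615 | .471 | .381 | .320 | .178 | $\sim 2/k$ |
| Optimal, vertex partition | .750 | .657 | .598 | .556 | .438 | $\sim 2/\sqrt k$ |

*Table 1: Ratios achievable with near-linear messages.*

**Our Analysis:** Our coreset is the support of an optimal solution to a quadratic program. Like the matching skeleton of [GKK12], it balances the load of a fractional assignment. Like the EDCS, it spreads weight over many edges. We do the second only for the weight in excess of one fractional matching, which is what allows us to handle odd components without loss.

Azarmehr, Behnezhad, and Roghani [ABR24] find the exact ratio of a single EDCS by classifying vertices according to their degree, their position in a Hall's witness, and their role in an optimal matching. We use a classification of the same kind, but in place of a numerically solved program we give an explicit dual certificate. Each vertex makes *payments* to its neighbors, and every edge of an optimal matching must collect one unit.

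For edge partitions, a vertex in a minimum cover of the union pays at most $1/2$ for each of $k-1$ players. It pays at most $9/8$ for the player who holds its optimal edge. These amounts add up to $(4k+5)/8$.

The lower bounds realize the tight cases of this accounting. They use Ruzsa–Szemerédi graphs in the style of [FLN+02, GKK12, Kap13], glued along hidden shared vertices as in [Kon15, AKLY16]. The new feature is that the shared vertices are themselves supplied by unbalanced blocks of other players.

## 2 Preliminaries

We write $N(A)$ for the neighborhood of a vertex set $A$, $V(M)$ for the endpoints of a matching $M$, and $z_+=\max\{z,0\}$. The first two facts below can be found in [LP86].

**Proposition 2.1** (Hall, König). *A bipartite graph $G(L,R)$ has a set $A\subseteq L$, called a Hall's witness, with $\mu(G)=|N(A)|+|L\setminus A|$. The set $N(A)\cup(L\setminus A)$ is a vertex cover. Every maximum matching matches $N(A)$ into $A$, and $L\setminus A$ into $R\setminus N(A)$.*

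**Proposition 2.2** (Tutte–Berge). *Every graph $H$ has a vertex set $C$ with $\mu(H)=|C|+\sum_K\lfloor |K|/2\rfloor$, where $K$ ranges over the components of $H-C$.*

**Proposition 2.3** (Nemhauser–Trotter [NT75]). *The vertices of any graph can be partitioned in polynomial time into $S,T,Z$ so that:*

- *all neighbors of $T$ lie in $S$;*
- *some matching matches $S$ into $T$;*
- *some permutation $\sigma$ of $Z$ maps every vertex to a neighbor.*

*Proof.* Take an optimal half-integral fractional vertex cover, and let $S,T,Z$ be the vertices of value $1,0,\frac12$. The first property is feasibility. If some $X\subseteq S$ had fewer than $|X|$ neighbors in $T$, then assigning $\frac12$ to $X$ and to these neighbors would give a cheaper cover. So Hall's theorem gives the second property.

The cover is also optimal on the graph induced by $Z$. By duality, that graph has a fractional perfect matching. This is a doubly stochastic matrix, and its support contains a permutation. ∎

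A *payment scheme* on a graph $H$ gives an amount $\mathrm{pay}(u,v)\ge0$ to each ordered pair of vertices, with $\mathrm{pay}(u,v)=0$ unless $uv\in H$. We let $\mathrm{in}(v)=\sum_u\mathrm{pay}(u,v)$ and $\mathrm{out}(v)=\sum_u\mathrm{pay}(v,u)$. Payments appear only in the analysis and are never communicated.

## 3 A New Sparsifier via a Quadratic Program

In this section, we construct the main part of both coresets. Let $B$ be a bipartite graph with sides $S$ and $T$ that has a matching covering $S$. Fix $0<c\le\frac12$ and an integer $\beta\ge1$.

Each edge $st$ has a *heavy* weight $h_{st}$ and a *light* weight $x_{st}$. We write
$$w_{st}=h_{st}+x_{st},\qquad d_s=\sum_t x_{st},\qquad \psi_s=1-c(1+d_s),\qquad \gamma=\frac{(1-c)^2}{4c}.$$

> **QP 1:** maximize $\sum_{s\in S}\big((1-c)d_s-\frac c2d_s^2\big)$ subject to
>
> $\sum_t h_{st}=1$ for all $s\in S$,
>
> $\sum_s w_{st}\le1$ for all $t\in T$,
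>
> $h_{st}\ge0$ and $0\le x_{st}\le1/\beta$ for all $st\in B$.

The program is feasible because $S$ can be matched. Fix the vector $d$ of some optimal solution. The feasible solutions with this vector form a polytope, and all of them are optimal. We take a vertex $(h,x)$ of this polytope and call $\{st:w_{st}>0\}$ the *core* of $B$. For rational $c$, it can be computed in polynomial time by convex quadratic programming [KTK79] followed by linear programming.

**Lemma 3.1.** *There are numbers $p_s$ for $s\in S$ and $y_t$ for $t\in T$ such that:*

- *(a) if $y_t>0$, then $\sum_sw_{st}=1$;*
- *(b) $p_s\le y_t$ for every edge $st$, with equality if $h_{st}>0$;*
- *(c) for every edge $st$, $y_t\le\psi_s$ if $x_{st}>0$, and $y_t\ge\psi_s$ if $x_{st}=0$;*
- *(d) $0\le y_t\le1-c$ and $0\le p_s\le\psi_s$.*

*Moreover, the core has at most $\big(\beta(\frac1c-1)+\frac1c+2\big)|S|$ edges.*

*Proof.* The derivative of the objective in $x_{st}$ is $\psi_s$. Since the constraints are linear, the Karush–Kuhn–Tucker conditions give multipliers $p_s$ and $y_t\ge0$ satisfying (a)–(c). Replace each multiplier by its minimum with $1-c$. This preserves (a)–(c), because $\psi_s\le1-c$.

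Every $s$ has an edge with $h_{st}>0$, so $p_s\ge0$ by (b). If $d_s=0$, then $p_s\le1-c=\psi_s$. Otherwise some $x_{st}$ is positive, and $p_s\le y_t\le\psi_s$. This proves (d). In particular, $\psi_s\ge0$, so $1+d_s\le1/c$.

It follows that at most $\beta(\frac1c-1)|S|$ light weights equal $1/\beta$. At a vertex of the polytope, the number of variables that are not at one of their bounds is at most the number of other tight constraints. There are $2|S|$ equalities for $S$. At most $|S|/c$ constraints for $T$ are tight, since the total weight is $\sum_s(1+d_s)\le|S|/c$. Adding these counts gives the bound. ∎

We define payments on the core by
$$\mathrm{pay}(t,s)=c\,w_{st},\qquad \mathrm{pay}(s,t)=y_t\,w_{st}.$$

**Lemma 3.2.** *For all $s\in S$ and $t\in T$,*
$$\mathrm{in}(s)=1-\psi_s\in[c,1],\quad \mathrm{in}(t)=y_t,\quad \mathrm{out}(t)\le c,\quad \mathrm{out}(s)\le p_s+d_s\psi_s\le p_s+\gamma.$$
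*Every edge $st$ of $B$ satisfies $\mathrm{out}(s)\le\mathrm{in}(t)+\gamma$. If $st$ is not in the core, then also $\mathrm{in}(s)+\mathrm{in}(t)\ge1$.*

*Proof.* The total weight at $s$ is $1+d_s$, which gives $\mathrm{in}(s)$. The total weight at $t$ is at most one, which bounds $\mathrm{out}(t)$, and (a) gives $\mathrm{in}(t)=y_t$.

By (b) and (c), $s$ pays $p_s$ per unit of heavy weight and at most $\psi_s$ per unit of light weight. Also, $d_s\psi_s=d_s(1-c-cd_s)\le\gamma$. The two statements about edges now follow from (b) and (c), respectively. ∎

## 4 The Coreset for Edge Partitions

In this section, we prove the first part of Theorem 1. We set $c=\frac12$ and $\beta=36$, so that $\gamma=\frac18$, $\psi_s=\frac{1-d_s}2$, and $0\le d_s\le1$.

Given a graph $G$, compute $S,T,Z,\sigma$ as in Proposition 2.3. The coreset $H(G)$ consists of the core of the bipartite graph between $S$ and $T$, together with the edges $z\sigma(z)$ for $z\in Z$. On the core, we use the payments of Section 3. In addition, each $z\in Z$ pays $\frac12$ to $\sigma(z)$, so $\mathrm{in}(z)=\mathrm{out}(z)=\frac12$.

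The cycles of $\sigma$ contain a matching with at least $|Z|/3$ edges, so $\mu(G)\ge|S|+|Z|/3$. By Lemma 3.1, $H(G)$ has at most $40|S|+|Z|\le40\mu(G)$ edges.

**Claim 4.1.** *The payments have the following properties:*

1. *$\mathrm{out}(v)\le\frac12$ for every vertex $v$;*
2. *$\mathrm{out}(u)\le\mathrm{in}(v)+\frac18$ whenever $u$ and $v$ are adjacent in $G$;*
3. *$\mathrm{in}(u)+\mathrm{in}(v)\ge1$ for every edge $uv\in G\setminus H(G)$.*

*Proof.* For $s\in S$, we have $\mathrm{out}(s)\le(1+d_s)\psi_s=(1-d_s^2)/2$. For $T$ and $Z$, the first property is immediate.

Every vertex of $S\cup Z$ receives at least $\frac12$. Thus the second property holds if $v\notin T$, and the third holds if $u,v\notin T$. The remaining cases concern edges between $S$ and $T$, where Lemma 3.2 applies. ∎

Now let $G=\bigcup_iG_i$ and $H=\bigcup_iH(G_i)$, and put
$$\Lambda=\frac98+\frac{k-1}2=\frac{4k+5}8.$$
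A subscript $i$ refers to the payments of player $i$. Fix a set $C$ for $H$ as in Proposition 2.2. Fix also a maximum matching $M^*$ of $G$, and partition it into matchings $M_i^*\subseteq G_i$. The sets $V_i=V(M^*_i)$ are pairwise disjoint.

For a component $K$ of $H-C$, let $\mathrm{in}_i^K(u)=\sum_{v\in K}\mathrm{pay}_i(v,u)$, and define
$$\mathrm{cost}_i(K)=\sum_{u\in K\cap V_i}\mathrm{in}_i^K(u)+\sum_{\substack{uv\in M_i^*\\ u,v\in K}}\big(1-\mathrm{in}_i(u)-\mathrm{in}_i(v)\big)_+ .$$
We bound $\mu(G)$ by means of two claims.

**Claim 4.2.** $\ \mu(G)\le\Lambda|C|+\sum_K\sum_i\mathrm{cost}_i(K)$.

*Proof.* Give each $v\in V_i$ the value $\frac98-\mathrm{out}_i(v)$ if $v\in C$, and the value $\mathrm{in}_i(v)$ otherwise. Consider an edge $uv\in M_i^*$ and apply Claim 4.1.

- If both endpoints are in $C$, their values sum to at least $\frac54$ by property 1.
- If exactly one is in $C$, their values sum to at least $1$ by property 2.
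- If they lie in different components of $H-C$, then $uv\notin H$. Their values sum to at least $1$ by property 3.
- If they lie in the same component $K$, any shortfall from $1$ is a term of $\mathrm{cost}_i(K)$.

Hence $\mu(G)$ is at most the sum of all values and shortfalls.

Payments travel along edges of $H$, so a vertex in a component $K$ is paid only from $K$ and from $C$. The payments from $K$ are included in $\mathrm{cost}_i(K)$. Those from $C$ total at most $\sum_{v\in C}\mathrm{out}_i(v)$ for player $i$.

It remains to bound what is charged to a vertex $v\in C$. If $v\in V_i$, this is at most
$$\Big(\frac98-\mathrm{out}_i(v)\Big)+\sum_{j=1}^k\mathrm{out}_j(v)\le\frac98+\frac{k-1}2=\Lambda.$$
If $v$ is unmatched in $M^*$, it is at most $k/2\le\Lambda$. ∎

**Claim 4.3.** *Every component $K$ of $H-C$ satisfies $\sum_i\mathrm{cost}_i(K)\le\Lambda\lfloor|K|/2\rfloor$.*

*Proof.* A single vertex has cost zero, so assume $\ell=|K|\ge2$. Fix a player $i$, omit the subscript from the payments, and let $U=K\cap V_i$.

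Call an edge of $M_i^*$ inside $K$ *short* if its shortfall is positive. Vertices of $S\cup Z$ receive at least $\frac12$, so a short edge has the form $st$ with $s\in S$ and $t\in T$. Its shortfall is $\psi_s-y_t$. We give two bounds on $\mathrm{cost}_i(K)$.

*A bound for small components.* A short edge and its two endpoints together contribute at most $1$. Any other $u\in U$ contributes $\mathrm{in}^K(u)\le1$. If $u\in T\cup Z$, this is at most $\frac12$. If $u\in S$, it receives at most $\frac12$ through heavy weight, and at most $\frac1{2\beta}$ through light weight from each other vertex of $K$. Therefore
$$\mathrm{cost}_i(K)\le|U|\cdot\min\Big\{1,\ \frac12+\frac{\ell-1}{72}\Big\}.\tag{1}$$

*A bound for large components.* Split every payment into a sender's share and a receiver's share. Payments made by vertices of $T\cup Z$ are split equally. For a payment from $s$ to $t$, the sender's share is $w_{st}(y_t-\frac14)_+$ and the receiver's share is $w_{st}\min\{y_t,\frac14\}$.

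Let $\mathrm{snd}(v)$ and $\mathrm{rcv}(v)$ be the totals of the shares of $v$ in the two roles. Then
$$\sum_{u\in U}\mathrm{in}^K(u)\le\sum_{v\in K}\mathrm{snd}(v)+\sum_{u\in U}\mathrm{rcv}(u).$$
For $z\in Z$, both totals are $\frac14$. For $t\in T$, we have $\mathrm{snd}(t)\le\frac14$ and $\mathrm{rcv}(t)\le\min\{y_t,\frac14\}$. For $s\in S$, Lemma 3.1 gives
$$\mathrm{rcv}(s)=\frac{1+d_s}4,\qquad \mathrm{snd}(s)\le\Big(p_s-\frac14\Big)_++\frac{d_s(1-2d_s)_+}4\le\frac{(1+d_s)(1-2d_s)_+}4 .$$
Thus every vertex has $\mathrm{snd}\le\frac14$. Every vertex also has $\mathrm{snd}+\mathrm{rcv}\le\frac12$. Indeed, for $s\in S$ the sum is at most $(1-d_s^2)/2$ if $d_s\le\frac12$, and at most $(1+d_s)/4$ otherwise.

Now let $st$ be a short edge. We use $p_s\le y_t$ and the identity $(y_t-\frac14)_++\min\{y_t,\frac14\}=y_t$. The four totals of $s$ and $t$, plus the shortfall, are at most
$$\frac{1+d_s}4+\frac{d_s(1-2d_s)_+}4+\frac14+y_t+(\psi_s-y_t)=1-\frac{d_s}4+\frac{d_s(1-2d_s)_+}4\le1.$$
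So the vertices of $U$ contribute at most $\frac12$ each on average, shortfalls included, and the other vertices of $K$ contribute at most $\frac14$ each. That is,
$$\mathrm{cost}_i(K)\le\frac{|U|}2+\frac{\ell-|U|}4=\frac{|U|+\ell}4.\tag{2}$$

*Summing over the players.* The sets $U$ of different players are disjoint. There are three cases.

- Suppose $k\ge5$. Then $\Lambda>3$, and (1) gives a total of at most $\ell\le3\lfloor\ell/2\rfloor$.
- Suppose $k\le4$ and $\ell\ge21$. Then (2) gives a total of at most $(k+1)\ell/4$, and
$$\Lambda\cdot\frac{\ell-1}2-\frac{(k+1)\ell}4=\frac{\ell-(4k+5)}{16}\ge0.$$
- Suppose $\ell\le20$. We use (1) and $\Lambda\ge\frac{13}8$. For $\ell=2$, the total is at most $1+\frac1{36}<\Lambda$. For $3\le\ell\le20$, it suffices to check that
$$\frac{13}{16}\Big(1-\frac1\ell\Big)-\frac12-\frac{\ell-1}{72}\ge0.$$
The left side is concave in $\ell$, and it is positive at $\ell=3$ and at $\ell=20$. ∎

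Together with Proposition 2.2, the two claims give $\mu(G)\le\Lambda\mu(H)$. This proves the first part of Theorem 1.

## 5 The Coreset for Vertex Partitions

In this section, we prove the first part of Theorem 2. Only one player has edges at a left vertex, so left vertices can afford larger payments than right vertices. Accordingly, we set $\beta=1$ and $c=1/(1+2\theta)$. This choice makes
$$\gamma=\frac{\theta^2}{1+2\theta}=(k-1)c .$$

Player $i$ computes a maximum matching $M$ and a Hall's witness $A\subseteq L_i$ of $G_i$. Let $S=L_i\setminus A$ and $T=R\setminus N(A)$, so that $M$ matches $S$ into $T$. The player sends the graph $H_i$ consisting of the core of $G_i[S\cup T]$ and the edges of $M$ that cover $N(A)$. By Lemma 3.1, it has at most
$$\Big(\frac2c+1\Big)|S|+|N(A)|\le(4\theta+3)\mu(G_i)$$
edges. On the core, we use the payments of Section 3. In addition, each vertex of $N(A)$ receives $1$ from its partner in $M$.

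**Claim 5.1.** *Every left vertex pays at most $1+\gamma$, and every right vertex pays at most $c$. Every edge $uv\in G_i$ with $u\in L_i$ satisfies*
$$\mathrm{out}(u)\le\mathrm{in}(v)+\gamma,\qquad \mathrm{out}(v)\le\mathrm{in}(u),\qquad \mathrm{out}(u)+\mathrm{out}(v)\le1+\gamma.$$
*If $uv\notin H_i$, then also $\mathrm{in}(u)+\mathrm{in}(v)\ge1$.*

*Proof.* Vertices of $A$, $S$, $T$, and $N(A)$ pay at most $1$, $1-c+\gamma$, $c$, and $0$, respectively. If $v\in N(A)$, then $\mathrm{in}(v)=1$ and $\mathrm{out}(v)=0$, and all four inequalities follow. Otherwise $v\in T$ and $u\in S$, and they follow from Lemma 3.2. ∎

**Claim 5.2.** *The union $H=\bigcup_iH_i$ satisfies $\mu(G)\le(1+\gamma)\mu(H)$.*

*Proof.* Let $C$ be a vertex cover of $H$ with $|C|=\mu(H)$, and let $M^*$ be a maximum matching of $G$. For an edge of $M^*$ held by player $i$, give each endpoint $v$ the following value:

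- $1+\gamma-\mathrm{out}_i(v)$ if $v\in C\cap L$;
- $1-\mathrm{out}_i(v)$ if $v\in C\cap R$;
- $\mathrm{in}_i(v)$ if $v\notin C$.

The four inequalities of Claim 5.1 correspond to the four ways the edge can meet $C$. In each case, the two values sum to at least $1$.

All payments to vertices outside $C$ come from $C$, and we charge them to their senders. A left vertex of $C$ makes payments for one player only, so its value and payments total at most $1+\gamma$. For a right vertex of $C$, they total at most $1+(k-1)c=1+\gamma$ if it is matched in $M^*$, and at most $kc\le1+\gamma$ otherwise. Hence $|M^*|\le(1+\gamma)|C|$. ∎

Since $1+\gamma=(1+\theta)^2/(1+2\theta)$, this proves the first part of Theorem 2.

## 6 Tight Lower Bounds

In this section, we prove the second parts of both theorems. We first construct the building blocks, then give a general communication bound, and finally choose the proportions for each model. Throughout, $0<\delta<1/2$ is a constant with $1/\delta$ an integer.

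### 6.1 Unbalanced Ruzsa–Szemerédi Graphs

A matching is *induced* if no other edge of the graph has both endpoints among its vertices. The following is a variant of the constructions in [FLN+02, GKK12, Kap13]. We include a proof because we need exact proportions.

**Lemma 6.1.** *Fix positive integers $a,b$, and let $q=a+b$ and $D=2q/\delta$. For every large multiple $r$ of $1/\delta$, let*
$$N=(qr)^{Dr},\qquad \tau=\lfloor e^{\delta^2r/(4q^2)}\rfloor=N^{\Omega(1/\log\log N)}.$$
*There is a bipartite graph with sides $P,Q$ of sizes $aN,bN$ that is the union of $\tau$ edge-disjoint induced matchings $M_1,\dots,M_\tau$, each with exactly $(1-\delta)abN/q$ edges.*

*Proof.* By Hoeffding's inequality, two random words in $[D]^r$ agree in more than $\delta r/q$ positions with probability at most $e^{-\delta^2r/(2q^2)}$. So there are $\tau$ words of which no two agree in that many positions. Their indicator vectors $u_1,\dots,u_\tau\in\{0,1\}^{Dr}$ satisfy $\langle u_j,u_j\rangle=r$, and $\langle u_i,u_j\rangle\le\delta r/q$ for $i\ne j$.

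Let $\mathbb A=\mathbb Z_{qr}^{Dr}$. For $x\in\mathbb A$, write $\langle u_j,x\rangle\bmod qr$ as $\alpha r+\xi$ with $0\le\alpha<q$ and $0\le\xi<r$. Call $\alpha$ the *$j$-phase* of $x$, and call $x$ *$j$-deep* if $\xi\ge\delta r$.

Partition $\{0,\dots,q-1\}$ into $I_P$ and $I_Q$ of sizes $a$ and $b$, and let $P=\mathbb A\times I_P$ and $Q=\mathbb A\times I_Q$. For all $\alpha\in I_P$, $\alpha'\in I_Q$, and $j$-deep $x$ of $j$-phase $\alpha'$, the set $M_j$ contains the edge
$$(x,\alpha)\ \text{—}\ \big(x+(\alpha-\alpha')u_j,\ \alpha'\big).$$
The point $x+(\alpha-\alpha')u_j$ is $j$-deep with $j$-phase $\alpha$. Each endpoint therefore determines the edge, so $M_j$ is a matching. It has the stated size because $\langle u_j,x\rangle$ is uniform in $\mathbb Z_{qr}$ for uniform $x$.

Suppose that $(x,\alpha)\in P$ and $(y,\alpha')\in Q$ both lie in $V(M_j)$. Then $x$ and $y$ are $j$-deep, with $j$-phases in $I_Q$ and $I_P$, respectively. So $\langle u_j,x\rangle$ and $\langle u_j,y\rangle$ are at cyclic distance more than $\delta r$. Along an edge of $M_i$ with $i\ne j$, this inner product changes by at most $(q-1)\delta r/q$. Hence no edge of $M_i$ lies inside $V(M_j)$, which proves both disjointness and inducedness. ∎

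We call this graph an *$(a,b)$-block*. A block *with pendants* has, in addition, a new leaf attached to each vertex of $P$.

### 6.2 A Communication Bound

A *layout* consists of a vertex set $V$ divided into classes, and a template graph $\Gamma_i$ for each player. Each template vertex is assigned a class, and $\Gamma_i$ contains disjoint edge sets $M_{i,1},\dots,M_{i,\tau}$ of equal size.

For every $J\in[\tau]^k$, the layout specifies class-preserving injections $f_i^J:V(\Gamma_i)\to V$ and a set $C^J\subseteq V$. The images of the edges of $M_{i,J_i}$ are called *special*. We say that the layout has *parameters* $(\kappa,\nu)$ if for every $J$:

1. $|C^J|\le\kappa$, and every non-special edge in the images of the templates has an endpoint in $C^J$;
2. each special edge is the image of only one template edge, over all players;
3. the images of the templates contain a matching with $\nu$ edges.

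A layout defines an input distribution. Choose $J$ uniformly, and choose a uniformly random class-preserving permutation $\Pi$ of $V$. Keep each edge of each template independently with probability $1-\delta$. Player $i$ receives the image of the kept edges of $\Gamma_i$ under $g_i=\Pi\circ f_i^J$. Here different players may hold the same non-special edge.

**Lemma 6.2.** *Suppose that a protocol with $\ell$-bit messages has ratio $\alpha$ on these inputs. If $\nu\ge10/\delta$ and $z=(1-2\delta)\alpha\nu-\kappa$ is positive, then*
$$\ell\ge\frac\tau k\Big(\frac{\delta z}2-1\Big).$$

*Proof.* Fix the public randomness so that the protocol succeeds with probability at least $2/3$ over the input. Let $W=(\Pi,J)$. Let $X_i$ record which edges of $\Gamma_i$ are kept, let $X_{i,j}$ be its restriction to $M_{i,j}$, and let $Y=(X_{i,J_i})_{i\in[k]}$. Let $F=(F_1,\dots,F_k)$ be the messages, so $F_i$ is a function of $(g_i,X_i)$.

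For each fixed $J$, the map $g_i$ is a uniformly random class-preserving injection. Hence $g_i$ is independent of $J_i$. Given $W$, the pairs $(X_i,F_i)$ are independent, and the law of $(X_{i,J_i},F_i)$ depends only on $(g_i,J_i)$. Using also the independence of $X_{i,1},\dots,X_{i,\tau}$, we obtain
$$I(Y;F\mid W)=\sum_{i=1}^k\frac1\tau\sum_{j=1}^\tau I(X_{i,j};F_i\mid g_i)\le\frac1\tau\sum_{i=1}^kI(X_i;F_i\mid g_i)\le\frac{k\ell}\tau.\tag{3}$$

By Chebyshev's inequality, $\mu(G)\ge(1-2\delta)\nu$ with probability at least $9/10$. A matching contains at most $\kappa$ non-special edges. So with probability more than $1/2$, the following event $E$ occurs: the output contains at least $z$ special edges, and $Y$ marks all of them as kept.

If $Y$ were resampled independently of $(W,F)$, then $E$ would have probability at most $(1-\delta)^z$. The relative entropy between the true experiment and this one is $I(Y;F\mid W)$. Applying the data processing inequality to the indicator of $E$ gives
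$$I(Y;F\mid W)\ge\frac z2\log_2\frac1{1-\delta}-1\ge\frac{\delta z}2-1.$$
Combining this with (3) proves the lemma. ∎

### 6.3 The Hard Instances

In both layouts, $M_{i,j}$ is the union of the $j$-th matchings of all blocks in $\Gamma_i$. For a given $J$, a block vertex of player $i$ is *active* if it lies in $V(M_{i,J_i})$, and *inactive* otherwise.

Certain vertices of $V$ are *hubs*. A player may *own* some hubs and *borrow* others. All remaining template vertices are mapped to vertices used by no other player. The number of vertices in each role will not depend on $J$, so $V$ and its classes can be fixed in advance.

**Claim 6.3.** *There are bipartite layouts, with the two sides as classes, for which $|V|$ and $\nu$ are $\Theta(N)$ and*
$$\frac\kappa\nu\le\frac{48+72\delta}{(1-\delta)(24k+30)}.$$

*Proof.* Each template is the disjoint union of:

- nine $(4,2)$-blocks with pendants, with $P$ on the left;
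- nine $(4,2)$-blocks with pendants, with $P$ on the right;
- $16k-28$ copies of the $(3,3)$-block.

All of these have $q=6$, so they share $N$ and $\tau$. The matchings in the two kinds of blocks have sizes $m_1=\frac43(1-\delta)N$ and $m_2=\frac32(1-\delta)N$.

The inactive $P$-vertices of the $(4,2)$-blocks of player $i$ are the hubs owned by $i$. There are $9(4N-m_1)=(24+12\delta)N$ of them on each side. We add $24k\delta N$ spare hubs on each side.

Player $i$ maps the following vertices injectively to hubs on the appropriate side that it does not own:

- in each $(4,2)$-block, the inactive $Q$-vertices and the pendants of the active $P$-vertices, which number $(2N-m_1)+m_1=2N$;
- in each $(3,3)$-block, all inactive vertices, which number $\frac32(1+\delta)N$ on each side.

There are enough hubs, because the demand on each side is
$$18N+(24k-42)(1+\delta)N\le24(k-1)N+24k\delta N.$$

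Let $C^J$ be the set of all hubs, so $\kappa=k(48+72\delta)N$. A non-special block edge has an inactive endpoint, since the matchings are induced, and this endpoint is a hub. Every pendant edge also has a hub as an endpoint. The endpoints of a special edge are used by only one player. This gives conditions 1 and 2.

The special edges and the pendant edges at the inactive $P$-vertices form a matching. Its size is
$$\nu=k\big((48+24\delta)N+18m_1+(16k-28)m_2\big)\ge(1-\delta)k(24k+30)N.\qquad∎$$

**Claim 6.4.** *For all positive integers $a,b$, there are vertex-partition layouts, with classes $L_1,\dots,L_k,R$, for which $|V|$ and $\nu$ are $\Theta(N)$ and*
$$\frac\kappa\nu=1-\frac{(1-\delta)\,ab}{(a+b)\big(a+\frac b{k-1}\big)}+O(1/N).$$

*Proof.* Let $m=(1-\delta)abN/(a+b)$ and $n_0=\lceil bN/(k-1)\rceil$. The template $\Gamma_i$ consists of one $(a,b)$-block with pendants, with $P$ on the left, and a separate matching with $n_0$ edges. All of its left vertices have class $L_i$.

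The right endpoints of the separate matching are the hubs owned by $i$. The inactive $Q$-vertices and the pendants of the active $P$-vertices number $(bN-m)+m=bN$. We map them injectively to the $(k-1)n_0$ hubs owned by the other players.

Let $C^J$ consist of all hubs and all inactive $P$-vertices, so $\kappa=k(n_0+aN-m)$. Conditions 1 and 2 hold as in the previous proof. The special edges, the pendant edges at the inactive $P$-vertices, and the separate matchings form a matching with $\nu=k(n_0+aN)$ edges. Hence $\kappa/\nu=1-m/(n_0+aN)$. ∎

*Proof of the second parts of Theorems 1 and 2.* Let $\rho$ be the claimed optimal ratio, and assume $\rho+\varepsilon\le1$. As $\delta\to0$, the bound in Claim 6.3 tends to $8/(4k+5)$. As $\delta\to0$, $N\to\infty$, and $b/a\to\theta$, the expression in Claim 6.4 tends to
$$1-\frac{\theta^2}{(1+\theta)^2}=\frac{1+2\theta}{(1+\theta)^2}.$$
We can therefore fix the constants so that $\delta\le\varepsilon/8$ and $\kappa/\nu\le\rho+\varepsilon/4$ for all large $N$. For $\alpha=\rho+\varepsilon$, Lemma 6.2 applies with $z\ge\varepsilon\nu/2$, and gives
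$$\ell=\Omega(\tau N)=N^{1+\Omega(1/\log\log N)}.$$

The inputs of Claim 6.4 are valid vertex partitions. In Claim 6.3, two players may hold the same edge between hubs, and we remove this overlap by a reduction.

Replace every vertex $v$ by copies $(v,j)$ for $j\in\mathbb Z_k$. Player $i$ replaces each of its edges $uv$, with $u$ on the left, by the $k$ edges $(u,j)(v,j+i)$. The new inputs are edge-disjoint, and their union has a matching of size $k\mu(G)$. Any matching of size $m$ in the new graph projects to a bipartite multigraph of maximum degree at most $k$ on the edges of $G$. By König's edge-coloring theorem, this contains a matching of size at least $m/k$. Thus a protocol for edge partitions on $k|V|$ vertices gives a protocol for the layout with the same ratio and message length.

Finally, consecutive admissible values of $N$ differ by a polylogarithmic factor. Padding with isolated vertices extends the bound to all large $n$. ∎

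## 7 Conclusion

We have determined the best approximation ratio for maximum matching in the simultaneous model with near-linear messages, for every fixed number of players. It is $8/(4k+5)$ for edge partitions and $(1+2\sqrt{k-1})/(k+2\sqrt{k-1})$ for vertex partitions. In both cases, a deterministic subgraph of linear size does as well as any randomized message of size $n\cdot\mathrm{polylog}(n)$. For edge partitions, general graphs are no harder than bipartite graphs.

Our results concern unweighted graphs, and the lower bounds are only slightly superlinear. It remains open whether the ratio $8/(4k+5)$ extends to weighted general graphs, and whether messages of size $n^{1+\delta}$, for a small constant $\delta>0$, allow a better one.

## References

[ABB+19] S. Assadi, M. Bateni, A. Bernstein, V. Mirrokni, and C. Stein. Coresets meet EDCS: algorithms for matching and vertex cover on massive graphs. SODA 2019.

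[ABR24] A. Azarmehr, S. Behnezhad, and M. Roghani. Bipartite matching in massive graphs: a tight analysis of EDCS. arXiv:2406.07630, 2024.

[AJX26] S. Assadi, M. Jiang, and M. Xiang. Semi-streaming matching in a single pass, I and II. arXiv:2607.14644 and arXiv:2607.14656, 2026.

[AK17] S. Assadi and S. Khanna. Randomized composable coresets for matching and vertex cover. SPAA 2017.

[AKLY16] S. Assadi, S. Khanna, Y. Li, and G. Yaroslavtsev. Maximum matchings in dynamic graph streams and the simultaneous communication model. SODA 2016.

[BS15] A. Bernstein and C. Stein. Fully dynamic matching in bipartite graphs. ICALP 2015.

[DNO14] S. Dobzinski, N. Nisan, and S. Oren. Economic efficiency requires interaction. STOC 2014.

[FLN+02] E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, and A. Samorodnitsky. Monotonicity testing over general poset domains. STOC 2002.

[GKK12] A. Goel, M. Kapralov, and S. Khanna. On the communication and streaming complexity of maximum bipartite matching. SODA 2012.

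[Kap13] M. Kapralov. Better bounds for matchings in the streaming model. SODA 2013.

[KMT21] M. Kapralov, G. Maystre, and J. Tardos. Communication efficient coresets for maximum matching. SOSA 2021.

[Kon15] C. Konrad. Maximum matching in turnstile streams. ESA 2015.

[KTK79] M. K. Kozlov, S. P. Tarasov, and L. G. Khachiyan. Polynomial solvability of convex quadratic programming. Doklady Akademii Nauk SSSR 248, 1979.

[LP86] L. Lovász and M. D. Plummer. *Matching Theory*. North-Holland, 1986.

[NT75] G. L. Nemhauser and L. E. Trotter. Vertex packings: structural properties and algorithms. Mathematical Programming 8, 1975.
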